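\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb C}\newcommand{\BE}{\mathbb E}
\newcommand{\BF}{\mathbb F}\newcommand{\BH}{\mathbb H}
\newcommand{\BP}{\mathbb P}\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}\newcommand{\BT}{\mathbb T}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CA}{\mathcal A}\newcommand{\CC}{\mathcal C}
\newcommand{\CH}{\mathcal H}\newcommand{\CO}{\mathcal O}
\newcommand{\CR}{\mathcal R}\newcommand{\CY}{\mathcal Y}
\newcommand{\fs}{\mathfrak s}\newcommand{\sK}{\mathsf K}
\newcommand{\hD}{\widehat\Delta}
\newcommand{\pair}[1]{\langle #1\rangle}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\End}{End}
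\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\NS}{NS}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\trop}{trop}

\begin{document}
\title[Non-vanishing in Griffiths groups]{Non-vanishing results in Griffiths groups for the modified diagonal cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the modified diagonal cycle of a complex curve $X$, or equivalently its Ceresa cycle, has infinite order modulo algebraic equivalence as soon as $K_{X^2}-\lambda_0\Delta$ is nef, where $\lambda_0$ is an absolute constant. This applies to every smooth plane curve of large degree, every smooth complete intersection curve of large genus, every curve of large systole, and all but finitely many Hurwitz curves.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The modified diagonal cycle in the Griffiths group}
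Let $X$ be a smooth projective connected curve of genus $g\geq2$ over $\BC$, with Jacobian $J$. A divisor class $e$ of degree one gives two homologically trivial $1$-cycles: the modified diagonal $\Delta_e$ on $X^3$ of Gross and Schoen \cite{GS}, and the Ceresa cycle $X-[-1]_*X$ on $J$, where $X$ is embedded by $x\mapsto x-e$. Their classes modulo algebraic equivalence, that is, in the Griffiths groups, do not depend on $e$. One of these classes is torsion if and only if the other is (see \cite{CvG} and \cite[Theorem 1.5.5]{Zha10}). In that case we call the two cycles \emph{algebraically trivial}.

They are algebraically trivial for hyperelliptic curves, and also for some other curves, found by Beauville--Schoen \cite{BS}, C.~Qiu--W.~Zhang \cite{QZ} and Laga--Shnidman \cite{LS} among others. Ceresa \cite{Cer} proved that they are algebraically non-trivial for a very general curve of genus $g\geq3$. His theorem gives no information about any particular curve. The Fermat quartic was treated by B.~Harris \cite{Har} and Bloch \cite{Blo}, and the Fermat curves of degree $4\le d\le1000$ by Otsubo \cite{Ots}. Recently Shnidman and Sweeting \cite{SS} proved algebraic non-triviality for a positive proportion of the plane curves of each degree $d\geq4$ over a number field.

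More is known about the weaker property of non-vanishing in the Chow group; see \cite{EM,KLQY} for Fermat and modular curves, and \cite{GZ,Hai,KT} for families. To pass from the Chow group to the Griffiths group, one usually needs to know the Hodge structure or the Galois representation of the curve in question. The purpose of this paper is to give a criterion which needs no such knowledge.

\subsection{A non-vanishing theorem}
Let $\Delta\subset X^2$ be the diagonal, and consider its Seshadri constant
$$\lambda(X)=\sup\{\lambda: K_{X^2}-\lambda\Delta\text{ is nef}\}.$$
The following theorem is proved in \S\ref{ss:proof}.

\begin{thm}\label{th:main}
There is an absolute constant $\lambda_0$ such that, for every complex curve $X$ with $\lambda(X)\geq\lambda_0$, the modified diagonal cycle and the Ceresa cycle of $X$ have infinite order modulo algebraic equivalence.
\end{thm}

In other words, if the cycles are algebraically trivial, then $X$ has an irreducible self-correspondence $D\neq\Delta$, of some bidegree $(d_1,d_2)$, with more than $(2g-2)(d_1+d_2)/\lambda_0$ fixed points counted with multiplicity. The hyperelliptic involution is the basic example of such a correspondence.

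The inequality $(K_{X^2}-\lambda(X)\Delta)^2\geq0$ gives
\begin{equation}\label{eq:sqrt}
\lambda(X)\leq2\sqrt g,
\end{equation}
so the theorem concerns curves of large genus. We have not computed $\lambda_0$. The theorem says nothing about curves of bounded gonality, for which $\lambda(X)$ is bounded.

\subsection{Hurwitz curves}
Qiu and Zhang proved that the modified diagonal of the Hurwitz curve of genus $7$ vanishes in the rational Chow group. They conjectured that this happens for only finitely many Hurwitz curves, that is, curves with $84(g-1)$ automorphisms \cite[Conjecture 1.3.2]{QZ}. In \S\ref{s:Hur} we prove a stronger statement.

\begin{thm}\label{th:Hur}
For all but finitely many Hurwitz curves, the modified diagonal cycle has infinite order modulo algebraic equivalence.
\end{thm}

\subsection{More examples}
In the following cases a lower bound for $\lambda(X)$ is elementary or known; see \S\ref{s:ex}.

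\begin{thm}\label{th:ex}
There are absolute constants $d_0,g_0,s_0$ such that the modified diagonal cycle and the Ceresa cycle have infinite order modulo algebraic equivalence for
\begin{enumerate}
\item every smooth plane curve of degree at least $d_0$;
\item every smooth complete intersection curve of genus at least $g_0$, in any projective space;
\item every curve whose hyperbolic systole is at least $s_0$.
\end{enumerate}
\end{thm}

\subsection{A local formula for the dualizing sheaf}
By specialization we may assume that $X$ is defined over a number field. Let $\omega$ be its admissible dualizing sheaf. S.~Zhang \cite{Zha10} expressed the Beilinson--Bloch height of the canonical modified diagonal as
\begin{equation}\label{eq:h}
h=\frac{2g+1}{2g-2}\,\omega^2-\varphi,
\end{equation}
where $\varphi=\sum_v\varphi_v$ is a sum of local invariants. Positivity of $h$ would not be enough for us, since an algebraically trivial cycle may have positive height.

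The main new point is that algebraic triviality forces $\omega^2$ itself to be a sum of local terms (Theorem \ref{th:formula}):
$$\omega^2=\varphi+3\sum_v\int G_v\,\nu_{T,v}.$$
Here $G_v$ is the Green function, and the measures $\nu_{T,v}$ come from an algebraic cycle $T$ on $X^4$ which serves as a substitute for the Weil operator. These measures are positive (\S\ref{s:pos}), and this yields an upper bound for $h$.

We contradict it by lower bounds for $h$. They come from Yuan's arithmetic Siu inequality \cite{Yua}, applied to a divisor on $X^2$ of the kind used by Vojta \cite{Voj}, with a truncated Green function as part of the metric. The closest earlier bound is $\omega^2\geq\frac{g-1}{2g+1}\varphi$, due to Wilms \cite{Wil22}. The comparison needs estimates for Green functions which are uniform in the genus, and these are proved in \S\ref{s:Green}.

\section{Proof of the non-vanishing theorem}

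In this section we prove Theorem \ref{th:main}, assuming two local statements, Propositions \ref{prop:Green} and \ref{prop:pos}. Throughout the paper, the constants implied by $\ll$ and $O(\cdot)$ are absolute unless a dependence is indicated.

\subsection{Admissible metrics}\label{ss:adm}
Let $X$ be defined over a number field $k$, which we enlarge whenever convenient. In particular $X$ has a split semistable model whose fibers have smooth components. The index $v$ runs over the finite places and the complex embeddings of $k$.

We use integrable adelic $\BQ$-line bundles \cite{Zha95b}, written additively, together with their curvature measures \cite{CLT} and Deligne pairings \cite[Theorem 4.1.3]{YZ}. A family of functions $f=(f_v)$ is identified with the trivial bundle with $\|1\|_v=e^{-f_v}$. On a curve, $dd^cf$ denotes its curvature and $\|f\|^2=-\int f\,dd^cf$ its Dirichlet energy. \emph{In this section, an integral or energy written without the index $v$ is summed over all $v$.} The subscripts $1,2$ denote pullbacks by the projections $p_1,p_2$ of a product, and $f^+=\max\{f,0\}$.

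We recall some facts from \cite{Zha93,Zha10}. The bundle $\xi=\omega/(2g-2)$ is nef, and its curvature is a probability measure $\mu_v$. Let $\hD$ be $\CO(\Delta)$ with the admissible metric, so that $\hD|_\Delta=-\omega$, and put $G_v=\log\|1\|_v$. This function is symmetric, and
$$dd^cG_v(x,\cdot)=\delta_x-\mu_v,\qquad\int G_v(x,\cdot)\,\mu_v=0.$$
At a finite place, $\mu_v$ is supported on the reduction graph $\Gamma_v$, and the same equations define a continuous function on $\Gamma_v^2$. Its pullback to the Berkovich space of $X^2$ is at least $G_v$, with equality almost everywhere for $c_1(\xi_1)c_1(\xi_2)$. We denote this function on $\Gamma_v^2$ also by $G_v$, and we push measures forward to $\Gamma_v$ and $\Gamma_v^2$ without comment.

Let $\Theta$ be a symmetric theta bundle on $J$ with its canonical metric, and let $P=m^*\Theta-\Theta_1-\Theta_2$ be the Poincar\'e bundle on $J^2$, where $m$ is the addition. Embed $X$ in $J$ using a $(2g-2)$-th root of the canonical class. On $X^2$ we have
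\begin{equation}\label{eq:P}
P=\xi_1+\xi_2-\hD-c_0,\qquad P\xi_1\xi_2=0,\qquad h=-P^3,
\end{equation}
where $c_0$ is a constant of arithmetic degree $\xi^2$ and $h$ is given by \eqref{eq:h}. The Deligne pairing along either projection is
\begin{equation}\label{eq:PP}
\pair{P,P}=-2\Theta|_X=-2g\xi+c_0.
\end{equation}
The measure $\nu_v=-c_1(P)_v^2$ on $X^2$ is positive, both of its marginals are $2g\mu_v$, and
$$\varphi_v=-\int G_v\,\nu_v.$$
One has $\varphi_v\geq0$, strictly at the infinite places. We measure error terms by
$$\fs=\omega^2+\varphi>0.$$

\begin{lem}\label{lem:scale}
Let $a_i:W\to J$ and $b_i:W'\to J$, $1\le i\le n$, be morphisms from projective varieties. On $W\times W'$ consider the mixed curvature measure of the $n$ bundles $(a_i\times b_i)^*P$ and of a complementary number of integrable bundles pulled back from $W'$. It vanishes unless $n=2\dim W$. If $n=2\dim W$, it is dominated by a sum of mixed curvature measures of semipositive bundles pulled back from $W$ and $W'$.
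\end{lem}

\begin{proof}
We may assume that the bundles from $W'$ are semipositive. For rational $r>0$, the bundles $\frac12(r\Theta_1+r^{-1}\Theta_2\pm P)$ are semipositive, with difference $P$ and sum $r\Theta_1+r^{-1}\Theta_2$. So our measure is dominated by the one in which each $P$ is replaced by this sum. Only the terms with exactly $\dim W$ factors from $W$ survive, and the bound is $r^{2\dim W-n}$ times a fixed measure. Let $r$ tend to $0$ or $\infty$.
\end{proof}

In particular $c_1(P)c_1(p_i^*M)=0$ on $X^2$ for every integrable $M$ on $X$. The next proposition is proved in \S\ref{s:Green}.

\begin{prop}\label{prop:Green}
Suppose that $g$ exceeds an absolute constant. There are functions $\tau_v\geq0$, smooth for infinite $v$, piecewise quadratic on $\Gamma_v$ for finite $v$, and zero at the places of good reduction, with the following properties. Put $F_v(x,y)=\max\{G_v(x,y),-\tau_v(x)\}$.
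\begin{enumerate}
\item $g\int\tau_v\,\mu_v+\|\tau_v\|^2\ll\varphi_v$.
\item $\int(F_v-G_v)\,\nu_v\leq\varphi_v/2$.
\item $\|F_v(x,\cdot)\|^2\ll\tau_v(x)$ and $\|F_v(\cdot,y)\|^2\ll\tau_v(y)$.
\item $\int G_v^+\,\nu_v\ll\varphi_v/\sqrt g$.
\item If $\pi$ is a positive measure with both marginals $2g\mu_v$, then $\int G_v\,\pi\leq8g\int G_v^+\,\mu_v\otimes\mu_v$.
\end{enumerate}
\end{prop}

\subsection{Algebraically trivial cycles}\label{ss:T}
Fix a complex embedding of $\bar k$, and put $H=H^1(X,\BR)=H^1(J,\BR)$. A tensor product of an even number of first cohomology groups of curves carries the Hodge inner product. Let $\Pi$ be the orthogonal projection onto the real span of the algebraic classes in such a space. If a map $u$ between two such spaces is induced by an algebraic correspondence, then so is its adjoint, which is the transposed correspondence up to sign. Hence
\begin{equation}\label{eq:Pi}
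u\circ\Pi=\Pi\circ u.
\end{equation}

Write the class of $P$ as $[P]=p'+p''$, with $p'\in H^{1,0}\otimes H^{0,1}$ and $p''\in H^{0,1}\otimes H^{1,0}$. Put
$$c=i(p'-p'')\in H^{\otimes2},\qquad\beta=\Pi(c\otimes c)\in H^{\otimes4}\subset H^4(X^4,\BR).$$
Up to sign, $c$ is $[P]$ twisted by the Weil operator. Let $T$ be a $2$-cycle on $X^4\subset J^4$ with real coefficients and class $\beta$; we may assume that it is defined over $k$. Exchanging the factors of $X^2$ exchanges $p'$ and $p''$, and so sends $c$ to $-c$. By \eqref{eq:Pi} we can therefore choose $T$ so that
\begin{equation}\label{eq:anti}
(12)_*T=-T,
\end{equation}
where $(12)$ exchanges the first two factors.

Let $(z_1,\dots,z_4,x,y)$ be the coordinates on $J^4\times J^2$. Write $P_{ix}$, $P_{iy}$, $P_{xy}$ for the pullbacks of $P$ by the indicated pairs of coordinates, and put
$$\Omega=P_{1x}P_{2y}P_{3x}P_{4y}.$$
The correspondence $P$ acts on $H$ as $-1$. So the cohomology class on $J^2$ obtained by integrating $\Omega$ over $T$ is $\iota^*\beta$, where $\iota(x,y)=(x,y,x,y)$. Note that $\iota^*(c\otimes c)=c^2$.

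For an integrable $L$ on $X^2$, let $\Omega\cdot L$ denote the intersection number on $T\times X^2$. Define measures $\nu_{T,v}$ on $X^2$ by
$$\Omega\cdot f=-\int f\,\nu_T.$$
By Lemma \ref{lem:scale}, $\nu_{T,v}$ is dominated by a multiple of $c_1(\xi_1)c_1(\xi_2)$. The following is proved in \S\ref{s:pos}.

\begin{prop}\label{prop:pos}
For every $v$, the measure $\nu_{T,v}$ (on $\Gamma_v^2$, if $v$ is finite) is positive.
\end{prop}

\begin{lem}\label{lem:marg}
For $M$ integrable on $X$ and $i=1,2$, we have $\Omega\cdot p_i^*M=P^2\cdot p_i^*M$. In particular, both marginals of $\nu_{T,v}$ are $2g\mu_v$.
\end{lem}

\begin{proof}
Take $i=1$. Consider the Deligne pairing of the four factors of $\Omega$ along $T\times J\times X\to J$, and $\pair{P,P}$ along $J\times X\to J$. Both are multiplied by $4$ under $[2]^*$. So both are symmetric bundles with canonical metrics, and they are determined by their cohomology classes. The classes $c^2$ and $[P]^2$ have the same integral over $X$, namely that of $2p'p''$. This integral is algebraic, so by \eqref{eq:Pi} it is also the integral of $\iota^*\beta$.
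\end{proof}

\begin{thm}\label{th:formula}
If the Ceresa cycle of $X$ is algebraically trivial, then
$$\omega^2=\varphi+3\int G\,\nu_T.$$
\end{thm}

\begin{proof}
For $1$-cycles $Y,Y'$ on $J$, consider the arithmetic intersection number
$$I(Y,Y')=(P^3)_{Y\times Y'}-3\,(\Omega P_{xy})_{T\times Y\times Y'}.$$
Each term has three factors linear in $x$ and three factors linear in $y$. Hence $I$ changes sign when $[-1]_*$ is applied to one argument, and $I(Z,Z)=4I(X,X)$ for $Z=X-[-1]_*X$. We claim that $I(Z,Z)=0$.

By assumption there are a smooth projective curve $S$, possibly disconnected, a $2$-cycle $\CY$ on $S\times J$ with components flat over $S$, and a $\BQ$-divisor $a$ of degree zero on each component of $S$, such that $Z=\CY_a$ as cycles. Taking Deligne pairings along $\CY\times Z\to S$ and $T\times\CY\times Z\to S$, we get an integrable adelic $\BR$-line bundle $M$ on $S$ with $M\cdot a=I(Z,Z)$. Its curvature vanishes at every place, by Lemma \ref{lem:scale} with $W$ a component of $\CY$ and $n=3$. So it suffices to show that the underlying class of $M$ in $\Pic(S)_\BR$ is zero, for then $M$ is constant on each component.

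This class is the image of $a$ under a divisorial correspondence on $S\times S$ with cohomology class
$$u(\beta_0)-3u(\beta),\qquad u(b)=(\CY\times\CY)^*\big(\iota^*b\cup[P]\big)\in H^1(S)\otimes H^1(S),$$
where $\beta_0=[P]\otimes[P]$. By \eqref{eq:Pi}, this is the image under $\Pi\circ(\CY\times\CY)^*$ of
$$[P]^3-3c^2[P]=(p'+p'')^3+3(p'-p'')^2(p'+p'')=4(p'^3+p''^3).$$
The right side lies in $H^{3,0}\otimes H^{0,3}+H^{0,3}\otimes H^{3,0}$. The map $\CY^*:H^3(J)\to H^1(S)$ has type $(-1,-1)$, and so kills $H^{3,0}$ and $H^{0,3}$. Thus the correspondence induces the zero map on $\Pic^0(S)_\BR$, and the claim follows.

We now know that $P^3=3\,\Omega\cdot P$ on $X^2$. By Lemma \ref{lem:marg} and \eqref{eq:PP},
$$\Omega\cdot(\xi_1+\xi_2-c_0)=-2(2g-1)\xi^2+2g\xi^2=-\frac{\omega^2}{2g-2}.$$
The restriction of $\Omega$ to $x=y$ is symmetric in $z_1,\dots,z_4$, so its intersection number on $T\times\Delta$ vanishes by \eqref{eq:anti}. Computing with the section $1$ of $\hD$ gives $\Omega\cdot\hD=\int G\,\nu_T$. By \eqref{eq:P} we obtain
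$$h=\frac{3\,\omega^2}{2g-2}+3\int G\,\nu_T.$$
Comparison with \eqref{eq:h} completes the proof.
\end{proof}

\begin{rmk}
Suppose that $X$ is hyperelliptic and that the Hodge group of $J$ is $\mathrm{Sp}_{2g}$. Then one finds $\nu_T=(4g^2\mu\otimes\mu+\nu)/(2g+1)$, and the theorem becomes the identity $\omega^2=\frac{2g-2}{2g+1}\varphi$ of \cite[Corollary 1.3.3]{Zha10}.
\end{rmk}

\subsection{An inequality of Siu type}
Call an adelic line bundle $L$ on $X^2$ \emph{relatively semipositive} if $L+p_1^*M$ is semipositive for some integrable $M$ on $X$. The next lemma is an analog on $X^2$ of an inequality of Autissier for arithmetic surfaces (see \cite[\S2.2]{Yua}). Related inequalities for fibrations over curves appear in \cite{Zha26}.

\begin{lem}\label{lem:Siu}
Let $L$ be relatively semipositive, with ample underlying bundle of self-intersection $d$. If $\eta$ is a nef adelic line bundle of degree one on $X$, then
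$$L^3\leq3d\,(L\eta_1\eta_2).$$
\end{lem}

\begin{proof}
Write $L=A-p_1^*M$ with $A$ and $M$ semipositive and $\deg M>0$. We first reduce to the case where $M$ is nef and $M^2=0$. The inequality is stable under uniform approximation of $M$ by semipositive metrics. So we may assume that $M$ comes from a normal model $\mathcal X$ of $X$. By \cite{CMPT} there is a finite morphism $f:\mathcal X\to\BP^1_{\CO_k}$. By a further approximation, the curvature of $M$ at infinity is smooth and vanishes near the ramification points of $f$.

Enlarging $k$, write $\BP^1_{\CO_k}$ as the quotient by $\pm1$ of an elliptic curve with good reduction everywhere. Let $M_0$ be $\CO(1)$ with the induced canonical metric. It is nef and $M_0^2=0$. Its curvature is the Dirac mass at the Gauss point at each finite place, and dominates a K\"ahler form at each infinite place. Hence $nf^*M_0-M$ is semipositive for large $n$, and we may replace $M$ by $nf^*M_0$.

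Adding a constant to $L$ changes both sides of the inequality equally, so we may assume that $A$ is nef. Yuan's theorem \cite[Theorem 2.2]{Yua}, which extends to nef adelic bundles by approximation, bounds the arithmetic Euler characteristic:
$$\chi_{\sup}(nL)\geq\big(A^3-3A^2\,p_1^*M\big)\frac{n^3}6+o(n^3).$$
As $M^2=0$, the expression in parentheses is $L^3$. The space of sections of $nL$ has dimension $dn^2/2+O(n)$. By Minkowski's theorem, a multiple of $L-c$ has a non-zero section of norm at most $1$ everywhere, for every constant $c$ of degree less than $L^3/3d$. Intersecting with $\eta_1\eta_2$ gives $L\eta_1\eta_2\geq\deg c$.
\end{proof}

\begin{lem}\label{lem:eta}
There is a nef metric $\eta$ on the underlying bundle of $\xi$ such that $\eta^2=0$ and $\xi\eta\ll\fs/g^2$. The function $\psi=\xi-\eta$ satisfies $\|\psi\|^2\ll\fs/g^2$.
\end{lem}

\begin{proof}
Let $c$ be a constant of degree $\fs/g^2$. By the arithmetic Nakai--Moishezon theorem \cite[Theorem 4.2]{Zha95a}, applied to an approximating model, a large multiple $n(\xi+c/2)$ has a basis of sections of norm at most $1$. Taking integral combinations with coefficients $O(n)$, we find two sections of $n(\xi+c)$ of norm at most $1$ without common zero on $X$. They define a map to $\BP^1$. Let $n\eta$ be the pullback of $\CO(1)$ with the metric of the naive height. Then $\eta$ is nef, $\eta^2=0$, and $\xi+c-\eta\geq0$. So $\xi\eta\leq\xi^2+\deg c$, and $\|\psi\|^2=2\xi\eta-\xi^2$.
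\end{proof}

\subsection{Lower bounds for the height}

\begin{prop}\label{prop:lower}
Suppose that $K_{X^2}-\lambda\Delta$ is ample, with $\lambda$ larger than an absolute constant. Let $\sigma$ be either $0$ or the function $\tau$ of Proposition \ref{prop:Green}, and put $E(x,y)=(G(x,y)+\sigma(x))^+$. For rational $0<\kappa\leq8$,
$$h\geq6\kappa g\int E\,\mu\otimes\mu-\big((1+\kappa)^3-1\big)\int E\,\nu-\kappa^3\|\sigma\|^2-O(\fs/\lambda).$$
\end{prop}

\begin{proof}
Put $F=E-\sigma_1=\max\{G,-\sigma_1\}$; at a finite place it factors through $\Gamma_v^2$ (see \S\ref{ss:graph}). Let $\eta,\psi$ be as in Lemma \ref{lem:eta}, and let $\mu'=\mu-dd^c\psi$ be the curvature of $\eta$. We have $\int\tau\mu'\leq\int\tau\mu+\|\tau\|\|\psi\|\ll\fs/g$. Taking positive parts does not increase energy. So for both choices of $\sigma$, Proposition \ref{prop:Green} (3) gives
\begin{equation}\label{eq:slices}
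\int\|F(x,\cdot)\|^2\,m(x)+\int\|F(\cdot,y)\|^2\,m(y)\ll\fs/g,\qquad m\in\{\mu,\mu'\},
\end{equation}
where the energies are taken at each place before summing.

Let $N=\lceil2g/\lambda\rceil$, so that $N\geq\sqrt g\geq17$ by \eqref{eq:sqrt}. Put
$$L=N(\eta_1+\eta_2)+R,\qquad R=P+\kappa F+u_2,\qquad u=(1+2\kappa)\psi+\text{constant},$$
with the constant chosen so that $R\eta_1\eta_2=0$. The underlying bundle of $L$ is that of $(N+1)(\xi_1+\xi_2)-\hD$, which is ample.

We check that $L$ is relatively semipositive. This holds for $\xi_2\pm P$, by \eqref{eq:PP} and the semipositivity of $g\Theta_1+g^{-1}\Theta_2\pm P$. It therefore holds for $D=\hD-\sigma_1$. Choose a semipositive $M$ of large degree such that $D+p_1^*M$ is semipositive. The metric of $\hD+F+p_1^*M$ is the minimum of the metric of $D+p_1^*M$ and of the singular metric induced by $p_1^*M\subset(p_1^*M)(\Delta)$. It is semipositive, as one sees by approximating both with Fubini--Study metrics. Now, up to a pullback by $p_1$,
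$$L=(N-1-2\kappa)\eta_2+(1+\kappa)(\xi_2+P)+\kappa(\hD+F).$$

Since $\eta^2=0$, we have $L\eta_1\eta_2=0$, and Lemma \ref{lem:Siu} gives
$$L^3=R^3+3NR^2(\eta_1+\eta_2)\leq0.$$
The bundle $P$ is flat on the fibers, so
$$R^2\eta_1=P^2\eta_1-\int\|\kappa F(x,\cdot)+u\|^2\,\mu'(x)=O(\fs/g)$$
by \eqref{eq:PP}, \eqref{eq:slices} and Lemma \ref{lem:eta}. Likewise $R^2\eta_2=O(\fs/g)$. Therefore
\begin{equation}\label{eq:R3}
R^3\leq O(\fs/\lambda).
\end{equation}

It remains to compute $R^3$ up to $O(\fs/\sqrt g)$, which is $O(\fs/\lambda)$ by \eqref{eq:sqrt}. The section $1$ of $D+E=\hD+F$ has norm one on the open set $\{E>0\}$. Curvature measures are local, so $E\cdot(D+E)\cdot B=0$ for every integrable $B$. Writing $R=Q+\kappa E$ with $Q=P-\kappa\sigma_1+u_2$, we get
$$R^3=Q^3+E\cdot(3\kappa Q^2-3\kappa^2QD+\kappa^3D^2).$$
Put $a=dd^c\sigma$ and $b=dd^cu=(1+2\kappa)(\mu-\mu')$. By \eqref{eq:P} and Lemma \ref{lem:scale}, the measure defined by the last parenthesis is
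$$-\big((1+\kappa)^3-1\big)\nu+\kappa^3a\otimes\mu-3\kappa^2(a+\mu)\otimes b+2\kappa^3\mu\otimes\mu.$$
By \eqref{eq:slices}, the bounds $\|\sigma\|^2\ll\fs$ and $\|u\|^2\ll\fs/g^2$, and Cauchy--Schwarz, the integrals of $F$ against $a\otimes\mu$, $a\otimes b$ and $\mu\otimes b$ are $O(\fs/\sqrt g)$. The integrals of $\sigma_1$ against these measures are $-\|\sigma\|^2$, $0$ and $0$. As $E\geq0$, it follows that
\begin{equation}\label{eq:RQ}
R^3\geq Q^3-\big((1+\kappa)^3-1\big)\int E\,\nu-\kappa^3\|\sigma\|^2-O(\fs/\sqrt g).
\end{equation}

Finally, $Q^3=-h-6g\int(u-\kappa\sigma)\mu$. Since $P\eta_1\eta_2=P\xi_1\xi_2=0$, the normalization of $u$ reads $\int u\mu'+\kappa\int F\,\mu'\otimes\mu'=0$. Replacing $\mu'$ by $\mu$, one factor at a time, changes the left side by $O(\fs/g^{3/2})$, again by \eqref{eq:slices} and Cauchy--Schwarz. Hence
$$Q^3=-h+6\kappa g\int E\,\mu\otimes\mu+O(\fs/\sqrt g).$$
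Together with \eqref{eq:R3} and \eqref{eq:RQ}, this proves the proposition.
\end{proof}

\subsection{Proof of the non-vanishing theorem}\label{ss:proof}
Suppose that the Ceresa cycle of $X$ is algebraically trivial and that $K_{X^2}-\lambda\Delta$ is ample, with $\lambda$ a large integer. We must bound $\lambda$. Both conditions spread out over a finitely generated $\overline\BQ$-algebra. After specializing, we may assume that $X$ is defined over a number field.

Put $\gamma=\int G^+\,\mu\otimes\mu$. By Proposition \ref{prop:pos} and Lemma \ref{lem:marg}, Proposition \ref{prop:Green} (5) applies to $\nu_{T,v}$. So Theorem \ref{th:formula} gives $\omega^2\leq\varphi+24g\gamma$, and
$$h\leq24g\gamma+O(\fs/g).$$
Proposition \ref{prop:lower} with $\sigma=0$ and $\kappa=8$, combined with Proposition \ref{prop:Green} (4), gives
$$48g\gamma\leq h+O(\fs/\lambda).$$
These two inequalities imply $h\leq O(\fs/\lambda)$.

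Now take $\sigma=\tau$. Then $\int E\,\mu\otimes\mu\geq\int\tau\mu$, and $\int E\,\nu\leq2g\int\tau\mu-\varphi/2$ by Proposition \ref{prop:Green} (2). Using Proposition \ref{prop:Green} (1), we obtain
$$h\geq\tfrac32\kappa\varphi-O(\kappa^2\varphi)-O(\fs/\lambda).$$
Choosing for $\kappa$ a small absolute constant, we conclude that $\varphi\ll\fs/\lambda$. Therefore $\fs\leq h+2\varphi\ll\fs/\lambda$. Since $\fs>0$, this bounds $\lambda$, and Theorem \ref{th:main} is proved. \qed

\section{Positivity of the local measures}\label{s:pos}

In this section we prove Proposition \ref{prop:pos}. The cup product $\pair{\ ,\ }$ on $H$ induces a symmetric form on $H\otimes H$, by which we regard $\beta$ as an endomorphism of $H\otimes H$.

\subsection{Infinite places}
The class $c$ is fixed by the Weil operator of $H\otimes H$. So $c\otimes c$ is a positive multiple of the orthogonal projection onto $\BR c$ for the Hodge inner product. The algebraic endomorphisms of $H\otimes H$ form a unital subalgebra stable under adjoints, and the orthogonal projection onto such a subalgebra preserves positivity. Thus $\beta$ is self-adjoint and positive semi-definite.

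For an algebraic correspondence, this means that it equals its transpose and has non-negative eigenvalues. These properties do not depend on the embedding of $k$. So $\beta$ is positive semi-definite at every infinite place $v$.

For a continuous function $f\geq0$ on $X_v(\BC)$, define $e_f\in\End(H)$ by $\pair{e_f\alpha,\alpha'}=\int f\,\alpha\wedge\alpha'$ for harmonic forms $\alpha,\alpha'$. It is positive semi-definite. The measure $-\nu_{T,v}$ is the restriction to $X^2$ of the invariant form representing $\iota^*\beta$, and
$$\iota^*(\alpha_1\otimes\alpha_2\otimes\alpha_3\otimes\alpha_4)=-(\alpha_1\wedge\alpha_3)(x)\wedge(\alpha_2\wedge\alpha_4)(y).$$
Hence, for $f,f'\geq0$,
\begin{equation}\label{eq:trace}
\int f(x)f'(y)\,\nu_{T,v}=\Tr\big(\beta\circ(e_f\otimes e_{f'})\big)\geq0.
\end{equation}

\subsection{Constant forms}
Now let $v$ be finite, of residue characteristic $p\neq\ell$. We rescale the valuation so that its values are rational. Our aim is an $\ell$-adic version of \eqref{eq:trace}.

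Let $A$ be a power of $J$. We have the Raynaud uniformization $A^{\rm an}=\BE/\Lambda$, where $\BE$ is an extension of an abelian variety with good reduction $B_0$ by a split torus $\BT$. Let $N$ be the cocharacter lattice of $\BT$. The map $\trop:\BE\to N_\BR$ identifies $\Lambda$ with a lattice. A Frobenius element $\Phi$ splits the weight filtration:
\begin{equation}\label{eq:split}
H^1(A_{\bar k},\BQ_\ell)=\Hom(\Lambda,\BQ_\ell)\oplus H^1(B_0,\BQ_\ell)\oplus\Hom(N,\BQ_\ell)(-1).
\end{equation}

By a \emph{constant form} on $A$ we mean a pair $Q=(\CH,q)$, where $\CH\in\NS(B_0)_\BQ$ and $q$ is a rational quadratic form on $N_\BR$. The bilinear form of $q$ pairs $\Lambda$ with $N$. So $Q$ has a class $[Q]\in H^2(A_{\bar k},\BQ_\ell(1))$, by \eqref{eq:split}. A symmetric line bundle on $A$ defines a constant form with the same class: on $\BE$, its canonical metric is a model metric with reduction $\CH$, multiplied by $e^{-q\circ\trop}$. In general a constant form does not come from a line bundle on $A$.

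Let $W\subset A$ be a subvariety of dimension $d$. Replace $W$ by a strictly polystable alteration, dividing by the degree of the alteration in what follows. A face $\sigma$ of dimension $j$ of the skeleton maps affinely to $N_\BR$, and the corresponding closed stratum $W_\sigma$, of dimension $d-j$, maps to $B_0$. Both maps are defined up to translation. Using integral coordinates $w$ on each face, put
\begin{equation}\label{eq:MA}
Q^d|_W=\sum_\sigma\frac{d!}{(d-j)!}\,(\CH^{d-j}\cdot W_\sigma)\,\det\Hess(q|_\sigma)\,dw.
\end{equation}
Mixed products are defined by polarization. For forms coming from line bundles, \eqref{eq:MA} is the curvature measure of the canonical metrics. This is Gubler's formula \cite{Gub}, in the polystable version of Gubler and Stadl\"oder \cite[\S\S5--6]{GuS}.

\begin{lem}\label{lem:mass}
For every constant form $Q$, the total mass of $Q^d|_W$ equals the $\ell$-adic intersection number $[W]\cdot[Q]^d$. In particular this number is rational.
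\end{lem}

\begin{proof}
Both sides are polynomials in $Q$, so we may assume that $\CH$ is ample and $q$ is positive definite. As in \cite[\S3]{GuS}, approximate $q$ by a convex rational piecewise linear function $\tilde q$ such that $\tilde q-q$ is $\Lambda$-periodic and the domains of linearity are transversal to the images of the faces. These domains define a Mumford model $\mathfrak A=\mathfrak E/\Lambda$. We construct a $\BQ$-line bundle on its reduced special fiber $\mathfrak A_s$, using that every point of a semiabelian variety over $\overline\BF_p$ is torsion.

The group $\Lambda$ acts on $B_0$ by torsion translations. So a multiple of the projection $\mathfrak E_s\to B_0$ descends to $\mathfrak A_s$, and $\CH$ defines a $\BQ$-line bundle on $\mathfrak A_s$. Its class specializes to $[(\CH,0)]$ on the generic fiber.

Next consider the toric bundle $\CO(\tilde q)$ on $\mathfrak E$. For $l\in\Lambda$ the function $\tilde q(\cdot+l)-\tilde q$ is affine. Its slope is the character $m_l$ of $\BT$ obtained by pairing with $l$ through $q$. So translation by $l$ changes $\CO(\tilde q)|_{\mathfrak E_s}$ by the element of $\Pic^0(B_0)$ attached to $m_l$. After passing to a multiple, this element is trivial for all $l$, and the obstruction to a $\Lambda$-linearization is an alternating pairing with values in $\overline\BF_p^\times$. A further multiple therefore descends to $\mathfrak A_s$. The class of the descended bundle on the generic fiber is fixed by a power of $\Phi$, and it vanishes on $\BE$, where $\CO(\tilde q)$ is trivial. By the spectral sequence of the covering $\BE\to A^{\rm an}$ and by weights, it is determined by its image in $\Hom(\Lambda,H^1(\BT,\BQ_\ell(1)))$. This image is the Kummer class $l\mapsto m_l$ of the factor of automorphy. So the class is $[(0,q)]$.

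Thus $[W]\cdot[Q]^d$ is the degree of $\CH+\CO(\tilde q)$ on the specialization of $W$. This degree is computed in \cite[\S5]{GuS}, one component at a time; the computation takes place on the special fiber and uses $\CH$ only there. The result is the total mass of \eqref{eq:MA}, with the real Monge--Amp\`ere measure of $\tilde q|_\sigma$ in place of $\det\Hess(q|_\sigma)\,dw$. Let $\tilde q$ tend to $q$.
\end{proof}

\subsection{Finite places}
Take $A=J$. Then $N=H_1(\Gamma_v,\BZ)$, and $B_0$ is the product of the Jacobians of the components $X_a$, where $a$ runs over the vertices of $\Gamma_v$. We may assume that all endomorphisms of $B_0$ are defined over the residue field. The algebra
$$\CR=\End(B_0)_\BQ\times\End(N_\BQ)$$
acts on \eqref{eq:split}. Taking adjoints for the cup product is a positive involution of $\CR$: it is the Rosati involution on the first factor, and transposition for the length pairing on the second. Each $r\in\CR$ gives a constant form $P_r=(r\times1)^*P$ on $J^2$.

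For a vertex $a$, let $e_a\in\CR$ be the projector onto the Jacobian of $X_a$. For an edge $a$, let $z^a$ be the coefficient of $a$ in $z\in N_\BR$, and define $e_a\in\End(N_\BQ)$ by requiring that $P_{e_a}$ be the function $z^az'^a$ on $N_\BR^2$. All the $e_a$ are positive semi-definite elements of $\CR$.

Apply \eqref{eq:MA} to $\Omega$ on $T\times X\times X$, using the product of alterations of the components of $T$ with two copies of the semistable model of $X$. The faces are products $\sigma\times a\times a'$, where $a$ and $a'$ are vertices or edges. We integrate out the variable $x$.

If $a$ is a vertex, integration over $X_a$ turns $P_{1x}P_{3x}$ into $-P_{e_a}(z_1,z_3)$. If $a$ is an edge with coordinate $t$, then $P_{ix}$ is numerically trivial on the stratum, and its function on the face is $t\,z_i^a$ up to an affine function. Expanding the Hessian along the row and column of $t$ turns $P_{1x}P_{3x}$ into $-P_{e_a}(z_1,z_3)\,dt$. The variable $y$ is treated in the same way.

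By Lemma \ref{lem:mass}, and with the same sign as in \eqref{eq:trace}, the measure $\nu_{T,v}$ therefore has on $a\times a'$ the constant density
\begin{equation}\label{eq:dens}
-[T]\cdot[P_{e_a}(z_1,z_3)]\cdot[P_{e_{a'}}(z_2,z_4)]=\Tr\big(\beta\circ(e_a\otimes e_{a'})\big).
\end{equation}
Here we have embedded $\BQ_\ell$ in $\BC$ and identified the complexified $\ell$-adic cohomology with $H_\BC$. The next lemma completes the proof of Proposition \ref{prop:pos}. It resembles a case of the Hodge standard conjecture, but it can be proved directly.

\begin{lem}
If $e,e'\in\CR$ are positive semi-definite, then $\Tr(\beta\circ(e\otimes e'))\geq0$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:mass}, $\Tr(\beta\circ(r\otimes r'))$ is real for all $r,r'\in\CR$. So there is a unique $\bar\beta\in(\CR\otimes\CR)_\BR$ having the same traces as $\beta$ against $\CR\otimes\CR$. It is fixed by the involution, because $\beta$ equals its transpose. Since the involution is positive, it suffices to show that the eigenvalues of $\bar\beta$ are non-negative.

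The operator $\Phi$ on $H_\BC$ is semisimple. Let $\Phi_u$ be obtained from it by dividing each eigenvalue by its absolute value; this is the identity in weights $0$ and $2$. The monodromy operator and the weight grading define an action of $\mathrm{SL}_2$, which is trivial in weight $1$. Let $U\subset\mathrm{GL}(H_\BC)$ be the compact group topologically generated by $\Phi_u$ and $\mathrm{SU}(2)$. By Tate's theorem \cite{Tat}, the commutant of $U$ is $\CR_\BC$.

Let $\mathcal G$ be the group of all $u\in\mathrm{GL}(H_\BC)$ such that $u\otimes u$ commutes with $\beta$. As $T$ is defined over $k$, the operator $\beta$ commutes with Frobenius and monodromy, and so $U\subset\mathcal G$. As $\beta$ is self-adjoint for the Hodge metric, $\mathcal G$ is stable under adjoints. By \cite{Mos}, a $\mathcal G$-conjugate of $U$ is then unitary. Hence there is a $U$-invariant hermitian metric on $H_\BC$ for which $\beta$ is still positive semi-definite.

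The average of the conjugates of $\beta$ under $U\times U$ is therefore positive semi-definite. It lies in $\CR_\BC\otimes\CR_\BC$ and has the same traces against this algebra as $\beta$. So it equals $\bar\beta$.
\end{proof}

\section{Estimates for Green functions}\label{s:Green}

In this section we prove Proposition \ref{prop:Green}. We fix a place and drop it from the notation, working on a metrized graph or a Riemann surface. Write $G_x=G(x,\cdot)$ and $\bar\tau=\int\tau\mu$.

\subsection{A pointwise inequality}

\begin{lem}\label{lem:L1}
We have $G(x,y)\leq\int|G_x-G_y|\,\mu$.
\end{lem}

\begin{proof}
We may assume that $x\neq y$. The function $G_x-G_y$ has mean zero, with its minimum at $x$ and its maximum at $y$. Let $f=\max\{G_x,G_y\}$. Then $f(x)=G(x,y)$, and $dd^cf=m-\mu$ for a probability measure $m$ supported where $G_x=G_y$. Hence
$$G(x,y)-\int f\mu=\int G_x\,dd^cf=\int f\,m=\int f\mu-\|f\|^2.$$
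It remains to note that $2\int f\mu=\int|G_x-G_y|\mu$.
\end{proof}

Part (5) of the proposition follows, since $\int|G|\,\mu\otimes\mu=2\int G^+\mu\otimes\mu$. For part (4) we will show that every Lipschitz function $f$ satisfies
\begin{equation}\label{eq:Hankel}
\int|f(x)-f(y)|\,\nu\ll\|f\|\,(g\bar\tau)^{1/2}.
\end{equation}
It will also be clear from the construction that $\int(F-G)(z,x)\,\mu(z)\ll\bar\tau/g$ for all $x$. Granting this, apply \eqref{eq:Hankel} to $f=F(z,\cdot)$ and integrate against $\mu(z)$. By Lemma \ref{lem:L1} and part (3) we get $\int G^+\nu\ll\sqrt g\,\bar\tau$, and (4) follows from (1). So it remains to prove (1), (2), (3) and \eqref{eq:Hankel}.

\subsection{Finite places}\label{ss:graph}
Put $\tau(x)=-G(x,x)=\|G_x\|^2$. The minimum of $G_x$ on $\Gamma$ is at $x$. So $F=G$ on $\Gamma^2$, and (2) and (3) hold. On the Berkovich space, the Green function differs from that of the graph only at points lying over the diagonal of $\Gamma^2$, so $F$ factors through $\Gamma^2$.

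Let $K_\Gamma$ be the canonical divisor of $\Gamma$, and $\ell(\Gamma)$ its total length. Admissibility gives $dd^c\tau=\delta_{K_\Gamma}-(2g-2)\mu$. The formula for $\varphi$ in \cite[Theorem 1.3.1]{Zha10} then reads
$$4\varphi+\ell(\Gamma)=\int\tau\,\big((10g+2)\mu-\delta_{K_\Gamma}\big)=(8g+4)\bar\tau+\|\tau\|^2.$$
Cinkir \cite[Theorem 2.11]{Cin} proved that $\ell(\Gamma)\ll\varphi$, with an absolute constant. This gives (1).

Away from the diagonal and the vertices, $\sK=\partial_x\partial_yG$ is the reproducing kernel of the harmonic $1$-forms on $\Gamma$, and $\sK(y,y)\,dy\leq g\mu$. The measure $\nu$ is $2\sK^2\,dx\,dy$ plus point masses on the diagonal; this is \eqref{eq:dens} with $[P]\otimes[P]$ in place of $\beta$. Put $w=|f(x)-f(y)|$. As a function of $y$, the derivative $\partial_xG$ jumps only at $x$, where $w$ vanishes. Integration by parts in $y$ and Cauchy--Schwarz in $x$ give
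$$\iint w\,\sK^2=-\iint\partial_yw\;\partial_xG\;\sK\leq\int|f'(y)|\,\tau(y)^{1/2}\,\sK(y,y)^{1/2}\,dy.$$
This implies \eqref{eq:Hankel}.

\subsection{Infinite places}
Let $\alpha_1,\dots,\alpha_g$ be an orthonormal basis of the holomorphic forms, where $|\alpha|^2=\frac i2\alpha\wedge\bar\alpha$. Let $\sK(x,y)=\sum\alpha_j(x)\overline{\alpha_j(y)}$. Then $\nu=2|\sK|^2$, and $\partial_x\bar\partial_yG=\frac\pi2\sK$ off the diagonal. We use the inequality $\varphi>g-2\log g$ of Wilms \cite[Theorem 1.1]{Wil26}, valid for $g\geq3$, in the form
\begin{equation}\label{eq:Wilms}
g\ll\varphi.
\end{equation}

Let $\mathrm{inj}(x)$ be the hyperbolic injectivity radius at $x$. Choose a smooth function $r\leq\min\{1,\mathrm{inj}\}$, comparable to this minimum, such that $\log r$ has bounded hyperbolic gradient. Let $ds$ be the hyperbolic metric divided by $r$, and let $\CA$ be its total area. Pointwise norms are taken with respect to $ds$.

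Let $z_x$ be the coordinate of the Poincar\'e disc centered at $x$, multiplied by $4/r(x)$. The disc $U_x=\{|z_x|<1\}$ is embedded, and $ds$ is comparable to $|dz_x|$ on it. It follows that $g\mu\ll ds^2$.

Let $\phi_x(y)=\partial_xG(x,y)$, the derivative being taken in this coordinate. It is harmonic on $X\setminus\{x\}$, with polar part $-1/(2z_x)$ and $\mu$-mean zero. Fix a cutoff function $\chi$ equal to $1$ on $|z|\leq1/4$ and to $0$ on $|z|\geq1/2$, and put $\phi_x'=\phi_x+\chi(z_x)/(2z_x)$. We claim that
\begin{equation}\label{eq:dipole}
\|\phi_x'\|+\sup|\phi_x'|\ll1.
\end{equation}
Indeed, $dd^c\phi'_x$ is bounded, has mass zero, and is supported in $|z_x|\leq1/2$. The Poincar\'e inequality on $U_x$ bounds the energy. Interior estimates then bound the oscillation on $|z_x|\leq3/4$, and the maximum principle bounds it on $X$. Finally, the $\mu$-mean is bounded.

Put $\tau_0(x)=\lim_{y\to x}(\log|z_x(y)|-G(x,y))$. From \eqref{eq:dipole} and the symmetry of $G$ we get
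\begin{equation}\label{eq:Robin}
|d\tau_0|\ll1,\qquad G_x=\log|z_x|-\tau_0(x)+O(1)\quad\text{on }U_x.
\end{equation}
The function $G_x$ is superharmonic away from $x$, so $G_x\geq-\tau_0(x)-O(1)$ outside $U_x$. Since its mean is zero, $\tau_0\geq-O(1)$.

Define $\tau=\tau_0+C$ for a large absolute constant $C$, so that $\tau\geq1$. The function $(F-G)(x,\cdot)$ is supported where $|z_x|\ll e^{-C}$, and is at most $-\log|z_x|$. As $\nu\leq2g^2\mu\otimes\mu$, we have $\int(F-G)\nu\ll Ce^{-2C}g$. By \eqref{eq:Wilms}, part (2) holds for large $C$, and we fix such a $C$.

Green's formula gives $\|\max\{G_y,-t\}\|^2=\int(G_y+t)^+\mu$, which is $t+O(1)$ for $t\geq\tau(y)$. This proves the first half of (3). On $U_y$ we have $\tau=\tau(y)+O(1)$. So $F(\cdot,y)$ agrees with $\max\{G_y,-t\}$, for a suitable $t=\tau(y)+O(1)$, except on a subset of $U_y$ where it equals $-\tau$. The second half of (3) follows from \eqref{eq:Robin}.

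To prove \eqref{eq:Hankel}, integrate by parts in $y$ as in \S\ref{ss:graph}. The form $\overline{\sK}$ is holomorphic in $y$, and $w$ vanishes at the pole of $\phi_x$. Hence
$$\int w\,\nu\ll\int_y|df(y)|\int_x|\partial_xG|\,|\sK|.$$
The part of the inner integral outside $U_y$ is $O(\tau(y)^{1/2}\sK(y,y)^{1/2})$, by Cauchy--Schwarz and (3). The part over $U_y$ is $O(\sK(y,y)^{1/2})$, since there $|\partial_xG|\ll1/|z_y|$ and $|\sK|\ll\sK(y,y)^{1/2}$. This gives \eqref{eq:Hankel}.

By \eqref{eq:Robin} we have $\|\tau\|^2\ll\CA$. So part (1) follows from the next two lemmas.

\begin{lem}\label{lem:Wente}
We have $2g\bar\tau\leq\varphi+O(\CA)$.
\end{lem}

\begin{proof}
Put $E_x=(G_x+\tau(x))^+$. Since $2g\bar\tau-\varphi=\int(G+\tau_1)\nu$, it suffices to show that $\int E_x|\bar\partial\phi_x|^2\ll1$ for each $x$. The function $E_x$ vanishes on a disc $|z_x|\leq c$, with $c>0$ absolute. By \eqref{eq:dipole} we can modify $\phi_x$ in this disc to get a smooth function $\phi$ of bounded size and energy.

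On the support of $E_x$, the form $|\partial\phi|^2+|\bar\partial\phi|^2$ is a constant multiple of $dd^c|\phi|^2$. The form $|\partial\phi|^2-|\bar\partial\phi|^2$ is the Jacobian of $\phi$. By Wente's inequality, which holds on all compact surfaces with an absolute constant \cite{Top}, it equals $dd^cf$ for a function $f$ of oscillation $O(\|\phi\|^2)$. Now integrate by parts, using that $dd^cE_x$ has mass zero and total variation at most $2$.
\end{proof}

\begin{lem}
If $g$ exceeds an absolute constant, then $\CA\ll\varphi$.
\end{lem}

\begin{proof}
By the collar theorem, the short closed geodesics have at most $3g-3$ disjoint collars. Each is conformal to a cylinder $\CC=[-\ell,\ell]\times\BR/2\pi\BZ$, has hyperbolic area $\gg1$, and its flat metric is comparable to $ds$. We have $\CA\ll g+\sum\ell$. Let $\epsilon>0$ be a small constant.

\emph{Collars with $\ell\leq\epsilon\min_\CC\tau$.} Let $\mu_h$ be the hyperbolic probability measure. Up to a constant, $\tau_h=\tau+\log r$ compares the Arakelov and hyperbolic metrics, so $dd^c\tau_h=(2g-2)(\mu_h-\mu)$. Hence $\int\tau_h\mu_h\leq\int\tau_h\mu$. Since $r\leq1$ and $\int\log(1/r)\mu_h\ll1$, we get $\int\tau\mu_h\ll\bar\tau$. By Lemma \ref{lem:Wente}, these collars satisfy
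\begin{equation}\label{eq:short}
\sum\ell\ll\epsilon g\bar\tau\ll\epsilon(\varphi+\CA).
\end{equation}

\emph{The other collars.} On these we have $\tau\ll\ell/\epsilon$, by \eqref{eq:Robin}. We assume that $g$ and $\ell$ are large in terms of $\epsilon$; the collars so excluded contribute $O_\epsilon(g)$. Let $I=[-\ell/2,\ell/2]$. A holomorphic form of norm one is $O(\ell^{-1/2})$ over $I$, so the density of $\mu$ there is $O(1/(g\ell))$.

For $t\in I$, let $m_t$ be the uniform probability measure on the circle $c_t$ over $t$, and put
$$\mathsf G_t=\int G_x\,m_t(x),\qquad u_t=\partial_t\mathsf G_t.$$
The function $u_t$ has $\mu$-mean zero and drops by $1$ across $c_t$. Its differential extends to the harmonic form dual to the core circle. For a holomorphic form $\alpha$ of norm one, put $w(t)=\int u_t|\alpha|^2$. We claim that for a suitable $\alpha$,
\begin{equation}\label{eq:claim}
\ell\ll_\epsilon\int_Iw^2\,dt+\int_I\Big(\int u_t^2\,\mu\Big)dt.
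\end{equation}

Suppose first that the core separates. Let $V_t$ be the side of $c_t$ containing $c_{-\ell}$, and orient the collar so that $\mu(V_0)\leq1/2$. Then $u_t=1_{V_t}-\mu(V_t)$. The surface $V_{-\ell}$ has positive genus, so there is a non-zero real harmonic form $\theta$ which is exact on its complement. Some unit cylinder over $[-\ell,-\ell/2]$ carries a fraction $O(1/\ell)$ of the energy of $\theta$. Cut off the primitive of $\theta$ to a constant across this cylinder. Since $\theta$ minimizes the energy in its class, only a fraction $O(1/\ell)$ of its energy lies outside $V_t$. Taking $\alpha$ proportional to $\theta+i{*\theta}$, we get $w\geq1/4$ on $I$.

Suppose now that the core does not separate. Let $\theta$ be the harmonic form extending $du_t$, and take $\alpha$ proportional to $\theta+i{*\theta}$. Put $q=\frac1{2\pi}\int_X\theta\wedge*\theta$. Comparison with $dt/2\ell$ gives $q\leq1/(2\ell)$. Stokes' formula gives $\int_{c_t}*\theta=2\pi q$, so by Fourier expansion $\theta=q\,dt+O(\sqrt q\,e^{-\ell/2})$ over $I$. Applying Stokes' formula to $\int u_t\,\theta\wedge*\theta$, we find that the two boundary values of $u_t$ along $c_t$ are
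$$w(t)\pm\tfrac12+O(e^{-\ell/2}).$$
Moreover $w'(t)$ is the density of $|\alpha|^2-\mu$ in the variable $t$, so $w'\geq q-O(1/(g\ell))$. If $q\ell\geq\epsilon^2$, then $w'\geq\epsilon^2/(2\ell)$ on $I$, and \eqref{eq:claim} follows.

If $q\ell<\epsilon^2$, consider any $t\in I$ with $|w(t)|\leq1/8$. The function $f=\min\{|u_t|,1/4\}$ is continuous and equals $1/4$ near $c_t$. We have $\|f\|^2\leq q$, and $\|\mathsf G_t\|^2\ll\ell/\epsilon$ by \eqref{eq:Robin} and the lower bound following it. So
$$\tfrac14-\int f\mu=\int f\,dd^c\mathsf G_t\ll\sqrt{q\ell/\epsilon}\leq\sqrt\epsilon.$$
For small $\epsilon$ this gives $\int|u_t|\mu\geq1/8$. The claim is proved.

We sum \eqref{eq:claim} over the collars. Let $\Psi$ be the matrix with entries $\Psi_{jk}(x)=\frac i2\int G_x\,\alpha_j\wedge\bar\alpha_k$. By the definition of $\varphi$, we have $\varphi=2\sum\|\Psi_{jk}\|^2$. The function $w$ is the derivative of the circle average of a diagonal entry of $\Psi$ in a suitable orthonormal basis. Hence $\int_Iw^2\ll\int_\CC|d\Psi|^2$, and the first terms add up to $O(\varphi)$.

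For fixed $y$, the sum of the integrals $\int_Iu_t(y)^2dt$ is $O(\tau(y))$. Indeed, the circles disjoint from $U_y$ contribute $O(\|F(y,\cdot)\|^2)$, and $u_t(y)$ is bounded for the others by \eqref{eq:dipole}. So the second terms add up to $O(\bar\tau)$. With \eqref{eq:short} and Lemma \ref{lem:Wente}, we obtain
$$\CA\leq O(\epsilon)(\varphi+\CA)+O_\epsilon\big(g+\varphi+(\varphi+\CA)/g\big).$$
Choose $\epsilon$ small, then $g$ large, and use \eqref{eq:Wilms}.
\end{proof}

\section{Hurwitz curves}\label{s:Hur}

Theorem \ref{th:Hur} follows from Theorem \ref{th:main} once we know that only finitely many Hurwitz curves have $\lambda(X)<\lambda_0$. We do not assume anything about their systoles. Recall that a Hurwitz curve is a quotient $\BH/N$, where $N$ is a torsion-free normal subgroup of finite index in the $(2,3,7)$ triangle group. Let $\rho(x,y)$ denote the hyperbolic distance on $X$.

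\subsection{Correspondences with many fixed points}

\begin{lem}\label{lem:near}
There is a constant $R$ such that every Hurwitz curve $X$ of large genus with $\lambda(X)<\lambda_0$ carries an irreducible curve $D\subset X^2$, different from $\Delta$, which meets $\Delta$ and lies in $\{\rho<R\}$.
\end{lem}

\begin{proof}
Choose an irreducible $D$ with $(K_{X^2}-\lambda_0\Delta)\cdot D<0$. Then $D\cdot\Delta>0$, and so $D\neq\Delta$. Let $D'$ be the reduced union of the translates of $D$ under the diagonal action of $\Aut(X)$. Let $(d_1,d_2)$ be its bidegree, and $d=d_1+d_2$. By adjunction on each component, $D'^2\geq-K_{X^2}\cdot D'=-(2g-2)d$. The Hodge index theorem gives
$$(D'\cdot\Delta-d)^2\leq2g(2d_1d_2-D'^2)\leq gd^2+4g^2d.$$
As $D'\cdot\Delta>(2g-2)d/\lambda_0$, we get $d\ll\lambda_0^2$ for large $g$. So $D'$ has area $O(\lambda_0^2g)$.

Since $D$ is connected and meets $\Delta$, the curve $D'$ contains an orbit in $\{\rho=j\}$ for every integer $0\le j\leq\max_D\rho$. Each orbit has at least $12(g-1)$ points. The balls of a small absolute radius around these points are embedded and have bounded overlap, because the triangle group is fixed. By Lelong's inequality, $D'$ has area $\gg1$ in each of them. Hence $\max_D\rho\ll\lambda_0^2$.
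\end{proof}

\subsection{Proof of Theorem \ref{th:Hur}}
Suppose that there are infinitely many Hurwitz curves $\BH/N_n$ as in Lemma \ref{lem:near}. The triangle group has finitely many conjugacy classes of translation length at most $2R$. Passing to a subsequence, we may assume that all the $N_n$ contain the same ones. Put
$$X=\BH/N_1,\qquad\widetilde X=\BH\Big/\bigcap_nN_n.$$
Then $\widetilde X\to X$ is an infinite Galois covering, the triangle group acts on $\widetilde X$, and every non-trivial deck transformation moves every point by more than $2R$. So a pair $(x,y)\in X^2$ with $\rho(x,y)<R$ lifts to a pair $(\tilde x,\tilde y)$ at the same distance, uniquely up to a simultaneous deck transformation.

Let $\mathcal F$ be the set of real harmonic functions $u$ on $\widetilde X$ with $|du|\leq1$. It contains non-constant functions. If the deck group is not amenable, there is a non-constant bounded harmonic function \cite[Theorem 3]{LyS}, and its gradient is bounded. If the deck group is amenable, it does not have property (T). Then there is a non-constant equivariant harmonic map to a Hilbert space with an affine isometric action (Mok, Korevaar--Schoen; see \cite{KS} and \cite[Theorem 6.1]{Sha}), and we compose it with a linear form.

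The function
$$(x,y)\longmapsto\sup_{u\in\mathcal F}\,|u(\tilde x)-u(\tilde y)|$$
is continuous and plurisubharmonic on $\{\rho<R\}\subset X^2$, and it vanishes on $\Delta$. By the maximum principle it vanishes on the curve $D$ of Lemma \ref{lem:near}.

Let $(x_0,x_0)\in D$. Near $\tilde x_0$, write $u\in\mathcal F$ as the real part of a holomorphic function $f$. Then $f(\tilde x)=f(\tilde y)$ on a branch of $D$ through $(x_0,x_0)$. As $D\neq\Delta$, the function $f$ is not locally injective. So $\partial u$ vanishes at $\tilde x_0$ for every $u\in\mathcal F$.

Now $\sup_{u\in\mathcal F}|\partial u|$ descends to a non-zero continuous $\Aut(X)$-invariant conformal pseudo-metric on $X$. Its logarithm is subharmonic in every holomorphic coordinate. It therefore defines a positive curvature measure for the canonical bundle, of total mass $2g-2$. This measure has mass at least $1$ at each point of the orbit of $x_0$. But that orbit has at least $12(g-1)$ points, a contradiction. \qed

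\section{More examples}\label{s:ex}

We deduce Theorem \ref{th:ex} from Theorem \ref{th:main}.

\subsection{Curves in projective space}
Let $X\subset\BP^n$ be smooth of degree $d$. The forms $x_iy_j-x_jy_i$ cut out the diagonal scheme-theoretically. So $\CO(1,1)(-\Delta)$ is globally generated on $X^2$, and $\lambda(X)\geq(2g-2)/d$.

\begin{cor}
If $X$ has a projective embedding of degree at most $(2g-2)/\lambda_0$, then its modified diagonal cycle has infinite order modulo algebraic equivalence.
\end{cor}

For a complete intersection of multidegree $(d_1,\dots,d_{n-1})$, with all $d_i\geq2$, we have $(2g-2)/d=\sum(d_i-1)-2$. This is less than $\lambda_0$ for only finitely many $n$ and multidegrees. Parts (1) and (2) of Theorem \ref{th:ex} follow, with $d_0=\lambda_0+3$.

\subsection{Curves of large systole}
Let $r$ be the injectivity radius of $X$, that is, half of its systole. Hwang and To \cite{HT} proved that every irreducible curve $D\neq\Delta$ in $X^2$ has hyperbolic area at least $8\pi\sinh^2(r/4)\,(D\cdot\Delta)$. This area equals $2\pi K_{X^2}\cdot D$. Hence $\lambda(X)\geq4\sinh^2(r/4)$, and part (3) of Theorem \ref{th:ex} follows.

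\begin{thebibliography}{CMPT}

\bibitem[BS]{BS} A.~Beauville, C.~Schoen, \emph{A non-hyperelliptic curve with torsion Ceresa cycle modulo algebraic equivalence}, Int. Math. Res. Not. (2023); arXiv:2106.08390.

\bibitem[Blo]{Blo} S.~Bloch, \emph{Algebraic cycles and values of $L$-functions}, J. Reine Angew. Math. 350 (1984).

\bibitem[Cer]{Cer} G.~Ceresa, \emph{$C$ is not algebraically equivalent to $C^-$ in its Jacobian}, Ann. of Math. 117 (1983).

\bibitem[CLT]{CLT} A.~Chambert-Loir, A.~Thuillier, \emph{Mesures de Mahler et \'equidistribution logarithmique}, Ann. Inst. Fourier 59 (2009).

\bibitem[CMPT]{CMPT} T.~Chinburg, L.~Moret-Bailly, G.~Pappas, M.~Taylor, \emph{Finite morphisms to projective space and capacity theory}, J. Reine Angew. Math. 727 (2017).

\bibitem[Cin]{Cin} Z.~Cinkir, \emph{Zhang's conjecture and the effective Bogomolov conjecture over function fields}, Invent. Math. 183 (2011).

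\bibitem[CvG]{CvG} E.~Colombo, B.~van Geemen, \emph{Note on curves in a Jacobian}, Compositio Math. 88 (1993).

\bibitem[EM]{EM} P.~Eskandari, V.~K.~Murty, \emph{On Ceresa cycles of Fermat curves}, J. Ramanujan Math. Soc. 36 (2021).

\bibitem[GZ]{GZ} Z.~Gao, S.~Zhang, \emph{Heights of Ceresa and Gross--Schoen cycles}, arXiv:2407.01304.

\bibitem[GS]{GS} B.~Gross, C.~Schoen, \emph{The modified diagonal cycle on the triple product of a pointed curve}, Ann. Inst. Fourier 45 (1995).

\bibitem[Gub]{Gub} W.~Gubler, \emph{Non-archimedean canonical measures on abelian varieties}, Compositio Math. 146 (2010).

\bibitem[GuS]{GuS} W.~Gubler, S.~Stadl\"oder, \emph{Monge--Amp\`ere measures for toric metrics on abelian varieties}, arXiv:2204.12179.

\bibitem[Hai]{Hai} R.~Hain, \emph{The rank of the normal functions of the Ceresa and Gross--Schoen cycles}, Forum Math. Sigma (2025).

\bibitem[Har]{Har} B.~Harris, \emph{Homological versus algebraic equivalence in a Jacobian}, Proc. Nat. Acad. Sci. USA 80 (1983).

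\bibitem[HT]{HT} J.-M.~Hwang, W.-K.~To, \emph{Injectivity radius and gonality of a compact Riemann surface}, Amer. J. Math. 134 (2012).

\bibitem[KLQY]{KLQY} M.~Kerr, W.~Li, C.~Qiu, T.~Yang, \emph{Non-vanishing of Ceresa and Gross--Kudla--Schoen cycles associated to modular curves}, preprint (2024).

\bibitem[KT]{KT} M.~Kerr, S.~Tayou, \emph{On the torsion locus of the Ceresa normal function}, preprint (2024).

\bibitem[KS]{KS} N.~Korevaar, R.~Schoen, \emph{Global existence theorems for harmonic maps to non-locally compact spaces}, Comm. Anal. Geom. 5 (1997).

\bibitem[LS]{LS} J.~Laga, A.~Shnidman, \emph{Vanishing criteria for Ceresa cycles}, Compositio Math.

\bibitem[LyS]{LyS} T.~Lyons, D.~Sullivan, \emph{Function theory, random paths and covering spaces}, J. Differential Geom. 19 (1984).

\bibitem[Mos]{Mos} G.~D.~Mostow, \emph{Self-adjoint groups}, Ann. of Math. 62 (1955).

\bibitem[Ots]{Ots} N.~Otsubo, \emph{On the Abel--Jacobi maps of Fermat Jacobians}, Math. Z. 270 (2012).

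\bibitem[QZ]{QZ} C.~Qiu, W.~Zhang, \emph{Vanishing results in Chow groups for the modified diagonal cycles}, Tunis. J. Math. 6 (2024).

\bibitem[Sha]{Sha} Y.~Shalom, \emph{Rigidity of commensurators and irreducible lattices}, Invent. Math. 141 (2000).

\bibitem[SS]{SS} A.~Shnidman, N.~Sweeting, \emph{Griffiths non-vanishing in families of triple products of curves}, arXiv:2612.00332.

\bibitem[Tat]{Tat} J.~Tate, \emph{Endomorphisms of abelian varieties over finite fields}, Invent. Math. 2 (1966).

\bibitem[Top]{Top} P.~Topping, \emph{The optimal constant in Wente's $L^\infty$ estimate}, Comment. Math. Helv. 72 (1997).

\bibitem[Voj]{Voj} P.~Vojta, \emph{Siegel's theorem in the compact case}, Ann. of Math. 133 (1991).

\bibitem[Wil22]{Wil22} R.~Wilms, \emph{On arithmetic intersection numbers on self-products of curves}, J. Algebraic Geom. 31 (2022).

\bibitem[Wil26]{Wil26} R.~Wilms, \emph{A uniform lower bound for the Zhang--Kawazumi invariant and applications to the Bogomolov conjecture}, arXiv:2609.35736.

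\bibitem[Yua]{Yua} X.~Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. 173 (2008).

\bibitem[YZ]{YZ} X.~Yuan, S.~Zhang, \emph{Adelic line bundles on quasi-projective varieties}, arXiv:2105.13587.

\bibitem[Zha93]{Zha93} S.~Zhang, \emph{Admissible pairing on a curve}, Invent. Math. 112 (1993).

\bibitem[Zha95a]{Zha95a} S.~Zhang, \emph{Positive line bundles on arithmetic varieties}, J. Amer. Math. Soc. 8 (1995).

\bibitem[Zha95b]{Zha95b} S.~Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. 4 (1995).

\bibitem[Zha10]{Zha10} S.~Zhang, \emph{Gross--Schoen cycles and dualising sheaves}, Invent. Math. 179 (2010).

\bibitem[Zha26]{Zha26} S.~Zhang, \emph{Heights and energies of nef line bundles. II. Fibrations over curves}, arXiv:2611.23739.

\end{thebibliography}
\end{document}
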